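\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\TPJ}{\mathrm{TPJ}}
\newcommand{\MPJ}{\mathrm{MPJ}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\RC}{\mathrm{R}^{\to}}
\newcommand{\DC}{\mathrm{D}^{\to}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\E}{\mathbb{E}}

\title{Tight Bounds for One-Way Number-on-Forehead\\ Pointer Jumping on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pointer jumping is a central test case for one-way communication in the Number-on-Forehead (NOF) model. For $k$ players and a $b$-ary tree with $n=b^{k-1}$ leaves, $b$ bits suffice, and Viola and Wigderson (FOCS 2007) proved that $b/k^{O(k)}$ bits are necessary. These bounds agree for constant $k$, but the lower bound says nothing once $k$ reaches $\sqrt{\log n}$.

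In this paper, we determine the randomized complexity of the problem for all $b,k\geq 2$: it is $\Theta(b/k+\sqrt b)$. More precisely, if player $j$ may write $c_j$ bits, then the best advantage over a random guess is $\Theta\big(\min\{1,\sum_j\sqrt{c_j/b}\}\big)$. Thus neither of the earlier bounds has the right dependence on $k$.

We derive two further results. First, the deterministic complexity is $\Theta(b/k)$ for all $k\leq\sqrt{b/\log b}$. Second, pointer jumping on general graphs of width $n$ needs $\Omega(n^{1/(k-1)}/k)$ bits. This is superpolylogarithmic for all $k=o(\log n/\log\log n)$, whereas earlier bounds stopped before $\sqrt{\log n}$ players.

The lower bound replaces each forehead by many conditionally independent copies, and an entropy inequality shows that each player causes only an additive loss. The upper bound comes from a protocol in which each player picks the random choices that work best for the players who follow.
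\end{abstract}

\section{Introduction}

In the Number-on-Forehead (NOF) model of Chandra, Furst, and Lipton~\cite{CFL83}, each of $k$ players sees every input except their own. In the one-way version, the players speak once each, in a fixed order. Lower bounds for this version are already of great interest when $k$ is large: a superpolylogarithmic bound for every polylogarithmic number of players would place a function outside $\mathsf{ACC}^0$~\cite{Yao90,HG91,BT94}. Pointer jumping has long been a candidate for such a bound. It becomes easy when the players change their order, so the discrepancy method of Babai, Nisan, and Szegedy~\cite{BNS92} cannot show that it is hard. A proof has to use the order of speaking.

The problem has been studied for three decades. Following work on rounds by Nisan and Wigderson~\cite{NW93}, Wigderson proved an $\Omega(\sqrt n)$ bound for three players (see~\cite{BHK01}). For more players, a series of papers obtained lower bounds by limiting what the players can see~\cite{DJS98,Gro06,Cha07,Bro09}. Viola and Wigderson~\cite{VW09} gave the first strong lower bound for every constant number of unrestricted players. Their hard instances are $b$-ary trees with $n=b^{k-1}$ leaves, and their bound is $b/k^{O(k)}$. The trivial protocol for such trees uses $b$ bits.

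This settles the tree problem for constant $k$. However, the link to circuits concerns a growing number of players, and there the two bounds are far apart. The bound of~\cite{VW09} is nontrivial for $k\leq(\log n)^{1/2-\Omega(1)}$. For $k\geq\sqrt{\log n}$ it gives nothing, and it leaves open whether the players can solve the problem almost for free. This leads to the following question:

\begin{center}
\textit{How does the one-way complexity of tree pointer jumping depend on the number of players?}
\end{center}

An exponential loss in $k$ is familiar in the NOF model, and for the generalized inner product it is real~\cite{BNS92,Gro94}. Lower bounds with a polynomial loss are known for simultaneous messages~\cite{PRS97,BGKL03}, but those proofs use the fact that no player hears another. We show that, for pointer jumping, the loss is polynomial even when each player hears all earlier messages. We also show that some loss is unavoidable, and we determine it up to a constant factor.

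\subsection{Our Contribution}

We identify the nodes at depth $d$ of the complete $b$-ary tree with the strings in $[b]^d$.

\begin{definition}
Let $b,k\geq 2$. An input of the tree pointer jumping problem $\TPJ_{b,k}$ consists of $k$ layers
\[
X_j:[b]^{j-1}\to[b]\quad(1\leq j\leq k-1),\qquad X_k:[b]^{k-1}\to\{0,1\}.
\]
Let $v_0$ be the root, and let $v_j$ be the child of $v_{j-1}$ with label $X_j(v_{j-1})$. Then
\[
\TPJ_{b,k}(X_1,\dots,X_k)=X_k(v_{k-1}).
\]
Layer $X_j$ is on the forehead of player $j$. Players $1,\dots,k-1$ write on a blackboard in this order, and player $k$ announces the answer.
\end{definition}

Player $j$ knows the node $v_{j-1}$ and the answer below each of its $b$ children, but not which child is selected. So any one player can finish the task with $b$ bits. With $c\leq b$ bits, one player can give the last player an advantage of order $\sqrt{c/b}$. Our main theorem says that these advantages add up, and that no protocol does better by more than a constant factor.

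For integers $c_1,\dots,c_{k-1}\geq0$, let $\adv_{b,k}(c_1,\dots,c_{k-1})$ be the largest $\varepsilon$ such that some public-coin protocol, in which player $j$ writes $c_j$ bits, is correct with probability at least $1/2+\varepsilon$ on every input.

\begin{theorem}\label{thm:main}
Let $b,k\geq2$, let $c_1,\dots,c_{k-1}\geq0$ be integers, and put $\Lambda=\sum_{j=1}^{k-1}\sqrt{c_j/b}$. Then
\[
\tfrac1{10}\cdot\min\{1,\Lambda\}\;\leq\;\adv_{b,k}(c_1,\dots,c_{k-1})\;\leq\;20\cdot\min\{1,\Lambda\}.
\]
\end{theorem}

The constants do not depend on $k$, and there is no restriction on the relation between $b$ and $k$.

Our lower bound follows the party elimination plan of Viola and Wigderson~\cite{VW09}: removing a player turns one instance into many instances that share that player's message. The new ingredient is the accounting. We generate the instances by conditionally independent sampling, as in the entropy method for counting graph homomorphisms~\cite{KR11,Sze14}. Each instance is then distributed exactly as a real execution, so errors do not accumulate. A single entropy budget pays both for paths that merge and for information about the leaves.

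The protocol starts from a classical random access code with shared randomness (see~\cite{ALMO08}) and applies it recursively. Each player looks at two versions of the remaining random choices and selects the one that succeeds on more children. Sums of square roots are familiar as losses in two-party round elimination~\cite{SV08}. Here such a sum is achieved by a protocol, a quadratic saving similar in spirit to Raz's counterexample to strong parallel repetition~\cite{Raz11}.

\subsubsection{Applications of Our Main Theorem}

Write $\RC(f)$ and $\DC(f)$ for the randomized and deterministic one-way NOF complexity of $f$, counted as the total number of bits written.

\paragraph{Randomized complexity of tree pointer jumping.}
The previous bounds were $b/k^{O(k)}\leq\RC(\TPJ_{b,k})\leq b$. Optimizing the message lengths in Theorem~\ref{thm:main} closes this gap.

\begin{theorem}\label{thm:rand}
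For all $b,k\geq2$, we have $\RC(\TPJ_{b,k})=\Theta(b/k+\sqrt b)$. If the cost is instead the length of the longest message, then the complexity is $\Theta(1+b/k^2)$.
\end{theorem}

In particular, about $\sqrt b$ players can solve the problem with one bit each, and additional players save at most a constant factor.

\paragraph{Deterministic complexity of tree pointer jumping.}
To our knowledge, no deterministic protocol with cost $o(b)$ was known for any number of players. We drive the error of our protocol low enough that the first player can afford to name random choices that make no error at all.

\begin{theorem}\label{thm:det}
For all $b,k\geq2$, we have $\DC(\TPJ_{b,k})=O(b/k+\sqrt{b\log b})$. Hence $\DC(\TPJ_{b,k})=\Theta(b/k)$ whenever $k\leq\sqrt{b/\log b}$.
\end{theorem}

In terms of the number of leaves $n=b^{k-1}\geq4$, this range contains every $k\leq\log n/(2\log\log n)$.

\paragraph{Pointer jumping on general graphs.}
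Most of the literature concerns layered graphs in which paths may merge.

\begin{definition}
In $\MPJ_{n,k}$, the $k$ foreheads hold $i\in[n]$, maps $f_2,\dots,f_{k-1}:[n]\to[n]$, and $x\in\{0,1\}^n$, in this order. The goal is to compute $x(f_{k-1}(\cdots f_2(i)\cdots))$.
\end{definition}

The lower bound of~\cite{VW09} gives $n^{1/(k-1)}/k^{O(k)}$ for this problem. On the other side, Brody and Chakrabarti~\cite{BC08}, building on Pudl\'ak, R\"odl, and Sgall~\cite{PRS97}, found sublinear protocols for $k\geq3$. Brody and Sanchez~\cite{BS15} reduced the cost to $O(n\log\log n/\log n)$.

\begin{theorem}\label{thm:mpj}
For $2\leq k\leq1+\log n$, we have $\RC(\MPJ_{n,k})=\Omega(n^{1/(k-1)}/k)$. For all $n,k\geq2$, we have $\DC(\MPJ_{n,k})=O(n/k+\sqrt n)$.
\end{theorem}

The lower bound is $2^{\Omega(\log^\delta n)}$ for $k\leq\log^{1-\delta}n$ with fixed $\delta>0$, and it is superpolylogarithmic for all $k=o(\log n/\log\log n)$. The upper bound is smaller than that of~\cite{BS15} once $k=\omega(\log n/\log\log n)$.

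\section{Preliminaries}

All logarithms and entropies are in base two. We write $X_{<j}=(X_1,\dots,X_{j-1})$, and define $X_{>j}$ and $X_{\geq j}$ in the same way.

\paragraph{Communication complexity.}

\begin{definition}[One-way NOF protocol]
In a deterministic one-way protocol $\Pi$, player $j<k$ writes a message
\[
M_j=\Pi_j(X_{<j},M_{<j},X_{>j})\in\{0,1\}^{c_j},
\]
and player $k$ outputs $\Pi_k(X_{<k},M_{<k})$. The cost is $c_1+\dots+c_{k-1}$, and $c_j=0$ is allowed. A randomized protocol is a publicly sampled deterministic protocol, with the lengths $c_j$ fixed in advance.
\end{definition}

The quantity $\DC(f)$ is the least cost of a deterministic protocol for $f$. The quantity $\RC(f)$ is the least cost of a randomized protocol that is correct with probability at least $2/3$ on every input. Messages of variable length are discussed at the end of Section~\ref{sec:proof-rand}.

\paragraph{Information theory.}
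We use the chain rule, subadditivity of entropy, and the fact that conditioning does not increase entropy. We also need a standard change-of-measure inequality.

\begin{lemma}\label{lem:change}
Let $T$ and $Y$ be random variables with finite ranges, where $Y$ takes values in $\mathcal Y$. Let $U$ be uniform on $\mathcal Y$. Suppose that a real function $F$ satisfies $\E[2^{F(\tau,U)}]\leq2^a$ for every value $\tau$ of $T$. Then
\[
\E[F(T,Y)]\leq a+\log|\mathcal Y|-\Ent(Y\mid T).
\]
\end{lemma}

\begin{proof}
Fix $\tau$, and let $\mu$ be the law of $Y$ given $T=\tau$. By Jensen's inequality,
\[
\E_{y\sim\mu}[F(\tau,y)]+\Ent(\mu)
=\E_{y\sim\mu}\left[\log\frac{2^{F(\tau,y)}}{\mu(y)}\right]
\leq\log\sum_{y\in\mathcal Y}2^{F(\tau,y)}\leq a+\log|\mathcal Y|.
\]
Now average over $\tau$.
\end{proof}

\section{A One-Way NOF Lower Bound for Tree Pointer Jumping}\label{sec:lower}

This section proves the second inequality of Theorem~\ref{thm:main}. Let $\mathcal X_j$ be the set of possible values of layer $j$. The main step is the following bound for the uniform distribution. Its proof allows the messages to take values in arbitrary finite sets.

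\begin{lemma}\label{lem:uniform}
Let $\Pi$ be a deterministic one-way protocol, and let $X_1,\dots,X_k$ be independent and uniform. Put
\[
h_j=\Ent(M_j\mid M_{<j}),\qquad\lambda=\sum_{j=1}^{k-1}\sqrt{h_j/b}.
\]
Then $\Pi$ outputs $\TPJ_{b,k}(X_1,\dots,X_k)$ with probability at most $3/5+20\lambda^2$.
\end{lemma}

\begin{proof}[Proof of the second inequality of Theorem~\ref{thm:main}]
Consider a protocol with message lengths $c_j$ and advantage $\varepsilon\in(0,1/2]$. Run $r=\lceil\varepsilon^{-2}\rceil\leq\frac54\varepsilon^{-2}$ independent copies in parallel and output the majority. By Hoeffding's inequality, the error on each input is at most $e^{-2}<1/3$. Some fixing of the coins therefore gives a deterministic protocol that is correct on at least $2/3$ of the inputs and has $h_j\leq rc_j$.

Lemma~\ref{lem:uniform} gives $2/3\leq3/5+20r\Lambda^2$, so $r\Lambda^2\geq1/300$. Hence $\varepsilon^2\leq375\Lambda^2$ and $\varepsilon\leq20\Lambda$. Since also $\varepsilon\leq1/2$, the inequality follows.
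\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
Let $p$ be the success probability. For $j\in[k]$, call $P_j=(X_{<j},M_{<j})$ the \emph{history} before player $j$. It determines the node $v_{j-1}$. With this notation,
\[
M_j=\Pi_j(P_j,X_{>j}),\qquad P_{j+1}=(P_j,M_j,X_j),
\]
and the output is $\Pi_k(P_k)$. We will construct many histories that share the same leaf bits $X_k$, mostly end at different leaves, and together carry little information about $X_k$.

Fix positive integers $t_1,\dots,t_{k-1}$, to be chosen at the end. Let
\[
R_j=[t_1]\times\dots\times[t_{j-1}],\qquad m_j=|R_j|.
\]
We call the elements of $R_j$ \emph{runs}. Jointly with $X_1,\dots,X_k$, we define random states $S_j=(P_j^\rho)_{\rho\in R_j}$, which hold one history for each run. The state $S_1$ consists of the empty history. For $j<k$, we obtain $S_{j+1}$ from $S_j$ in three steps.
\begin{itemize}
\item For each $\rho\in R_j$, compute the message $N_j^\rho=\Pi_j(P_j^\rho,X_{>j})$. Let $N_j=(N_j^\rho)_{\rho\in R_j}$.
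\item Using fresh randomness, draw $Y_j^1,\dots,Y_j^{t_j}$ independently from the conditional law of $X_j$ given $(S_j,X_{>j})$. Let $Y_j=(Y_j^1,\dots,Y_j^{t_j})$.
\item For $\rho\in R_j$ and $s\in[t_j]$, set $P_{j+1}^{(\rho,s)}=(P_j^\rho,N_j^\rho,Y_j^s)$.
\end{itemize}
Each $Y_j^s$ is a copy of the whole layer $j$, and all runs $\rho$ use the same copies. Note that $S_{j+1}$ and $(S_j,N_j,Y_j)$ determine each other.

Every single run behaves like a real execution. That is, for all $j\in[k]$ and $\rho\in R_j$,
\begin{equation}\label{eq:honest}
(P_j^\rho,X_{\geq j})\ \text{ has the same law as }\ (P_j,X_{\geq j}).
\end{equation}
This is clear for $j=1$. Suppose it holds for $j$. By construction, $(S_j,Y_j^s,X_{>j})$ has the law of $(S_j,X_j,X_{>j})$. So $(P_j^\rho,Y_j^s,X_{>j})$ has the law of $(P_j,X_j,X_{>j})$. Applying $\Pi_j$ to the first and last components of both triples gives \eqref{eq:honest} for $j+1$.

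We track two nonnegative quantities:
\[
I_j=\MI(S_j;X_{\geq j}),\qquad K_j=t_j\log|\mathcal X_j|-\Ent(Y_j\mid S_j,N_j).
\]
The first measures what the state reveals about the remaining layers. The second measures how far the copies of layer $j$ are from being independent and uniform. The next lemma bounds all of them with one budget.

\begin{lemma}\label{lem:budget}
We have
\[
\frac{I_k}{m_k}+\sum_{j=1}^{k-1}\frac{K_j}{m_{j+1}}\leq\sum_{j=1}^{k-1}\frac{h_j}{t_j}.
\]
\end{lemma}

\noindent The proof is in Section~\ref{sec:budget}. For $\rho\in R_j$, let $v(\rho)$ be the node at depth $j-1$ determined by $P_j^\rho$. The following lemma, proved in Section~\ref{sec:merge}, bounds the number of runs that merge.

\begin{lemma}\label{lem:merge}
There is a set $A\subseteq R_k$, determined by $S_k$, such that the leaves $v(\rho)$ for $\rho\in A$ are distinct and
\[
\E\left[1-\frac{|A|}{m_k}\right]\leq\sum_{j=1}^{k-1}\left(\frac{K_j}{m_{j+1}}+\frac{t_j-1}{b}\right).
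\]
\end{lemma}

For $\rho\in R_k$, let $\xi_\rho=1$ if $\Pi_k(P_k^\rho)=X_k(v(\rho))$, and let $\xi_\rho=-1$ otherwise. By \eqref{eq:honest}, we have $\E[\xi_\rho]=2p-1$. Consider
\[
F(S_k,X_k)=\frac14\sum_{\rho\in A}\xi_\rho.
\]
Fix a value $\tau$ of $S_k$. This fixes $A$, the leaves $v(\rho)$, and the outputs $\Pi_k(P_k^\rho)$. If $X_k$ is replaced by a uniform $U\in\mathcal X_k$, then the $\xi_\rho$ with $\rho\in A$ are independent uniform signs, because their leaves are distinct. Using $\cosh z\leq e^{z^2/2}$, we get
\[
\E[2^{F(\tau,U)}]=\cosh\left(\frac{\ln2}{4}\right)^{|A|}\leq2^{m_k\ln2/32}\leq2^{m_k/40}.
\]
Since $\log|\mathcal X_k|-\Ent(X_k\mid S_k)=I_k$, Lemma~\ref{lem:change} gives $\E[F]\leq I_k+m_k/40$. Each run outside $A$ contributes at most $1$ to $\sum_\rho\xi_\rho$, so
\[
(2p-1)\,m_k\leq4I_k+\frac{m_k}{10}+\E[m_k-|A|].
\]
Divide by $2m_k$, and apply Lemma~\ref{lem:merge} and then Lemma~\ref{lem:budget}. This yields
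\begin{equation}\label{eq:final}
p\leq\frac12+\frac1{20}+2\sum_{j=1}^{k-1}\frac{h_j}{t_j}+\frac12\sum_{j=1}^{k-1}\frac{t_j-1}{b}.
\end{equation}

It remains to choose the number of copies. If $h_j=0$, take $t_j=1$. Otherwise $\lambda>0$, and we take $t_j=\lceil\sqrt{bh_j}/(10\lambda)\rceil$. Then
\[
\sum_j\frac{t_j-1}{b}\leq\frac1{10},\qquad
\sum_j\frac{h_j}{t_j}\leq10\lambda\sum_j\sqrt{h_j/b}=10\lambda^2.
\]
Substituting in \eqref{eq:final} gives $p\leq3/5+20\lambda^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:budget}}\label{sec:budget}

We show that, for every $j<k$,
\begin{equation}\label{eq:step}
I_{j+1}+K_j\leq t_jI_j+m_jh_j.
\end{equation}

\begin{proof}
The layer $X_j$ is uniform and independent of $X_{>j}$. Hence the chain rule gives $I_j=\alpha+\delta$, where
\[
\alpha=\MI(S_j;X_{>j}),\qquad
\delta=\MI(S_j;X_j\mid X_{>j})=\log|\mathcal X_j|-\Ent(X_j\mid S_j,X_{>j}).
\]
Since $S_{j+1}$ is equivalent to $(S_j,N_j,Y_j)$, the chain rule also gives
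\[
I_{j+1}=\alpha+\MI(N_j;X_{>j}\mid S_j)+\MI(Y_j;X_{>j}\mid S_j,N_j).
\]

For the second term, \eqref{eq:honest} shows that $(P_j^\rho,N_j^\rho)$ has the law of $(P_j,M_j)$. As $P_j$ contains $M_{<j}$, we obtain
\[
\MI(N_j;X_{>j}\mid S_j)\leq\Ent(N_j\mid S_j)\leq\sum_{\rho\in R_j}\Ent(N_j^\rho\mid P_j^\rho)=m_j\Ent(M_j\mid P_j)\leq m_jh_j.
\]

For the third term, we use that player $j$ does not see layer $j$. This makes $N_j$ a function of $(S_j,X_{>j})$. Given $(S_j,X_{>j})$, the copies are independent and each has the conditional law of $X_j$. Therefore
\[
\Ent(Y_j\mid S_j,N_j,X_{>j})=t_j\Ent(X_j\mid S_j,X_{>j})=t_j(\log|\mathcal X_j|-\delta).
\]
Subtracting this from $\Ent(Y_j\mid S_j,N_j)=t_j\log|\mathcal X_j|-K_j$ gives
\[
\MI(Y_j;X_{>j}\mid S_j,N_j)=t_j\delta-K_j.
\]
Altogether, $I_{j+1}+K_j\leq\alpha+t_j\delta+m_jh_j$. This implies \eqref{eq:step}, because $\alpha\geq0$ and $t_j\geq1$.

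Dividing \eqref{eq:step} by $m_{j+1}=t_jm_j$, we get
\[
\frac{I_{j+1}}{m_{j+1}}-\frac{I_j}{m_j}+\frac{K_j}{m_{j+1}}\leq\frac{h_j}{t_j}.
\]
The lemma follows by summing over $j$, since $I_1=0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:merge}}\label{sec:merge}

We discard a run as soon as it moves to a node that another retained run has already taken.

\begin{proof}
Let $A_1=R_1$. For $j<k$, define
\[
A_{j+1}=\big\{(\rho,s):\rho\in A_j,\ s\in[t_j],\ Y_j^s(v(\rho))\neq Y_j^{s'}(v(\rho))\text{ for all }s'<s\big\}.
\]
By induction, $A_j$ is determined by $S_j$, and the nodes $v(\rho)$ with $\rho\in A_j$ are distinct. We take $A=A_k$.

Let $L_j=t_j|A_j|-|A_{j+1}|$ be the number of runs discarded at step $j$. It is a function of $S_j$ and $Y_j$. Fix a value of $(S_j,N_j)$, and suppose that $Y_j$ is replaced by a uniform element $(U^1,\dots,U^{t_j})$ of $\mathcal X_j^{t_j}$. The pointers $U^s(v(\rho))$, for $\rho\in A_j$ and $s\in[t_j]$, are then independent and uniform in $[b]$. Reveal them in order of increasing $s$. Whatever has been revealed so far, the pair $(\rho,s)$ is discarded with probability at most $(s-1)/b$. So, under this replacement,
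\[
\E[2^{L_j}]\leq\prod_{s=1}^{t_j}\left(1+\frac{s-1}{b}\right)^{|A_j|}
\leq\exp\left(\frac{m_jt_j(t_j-1)}{2b}\right)\leq2^{m_{j+1}(t_j-1)/b}.
\]
Apply Lemma~\ref{lem:change} with $T=(S_j,N_j)$ and $Y=Y_j$. For the actual copies, it gives
\[
\E[L_j]\leq K_j+m_{j+1}\cdot\frac{t_j-1}{b}.
\]
The lemma now follows from the identity
\[
1-\frac{|A_k|}{m_k}=\sum_{j=1}^{k-1}\left(\frac{|A_j|}{m_j}-\frac{|A_{j+1}|}{m_{j+1}}\right)=\sum_{j=1}^{k-1}\frac{L_j}{m_{j+1}}.\qedhere
\]
\end{proof}

\section{A Matching Protocol for Tree Pointer Jumping}\label{sec:upper}

This section proves the first inequality of Theorem~\ref{thm:main} and then derives the applications.

The protocol is specified by a set $J\subseteq[k-1]$ of speaking players and a block size $w_j\geq1$ for each $j\in J$. Player $j\in J$ will write $\lceil b/w_j\rceil$ bits, and the other players are silent. We first pad the tree so that, for $j\in J$, every node at depth $j-1$ has $w_j\lceil b/w_j\rceil$ children. New pointers and leaf bits are set to fixed values, which does not change the answer. We split the children of each such node into $\lceil b/w_j\rceil$ blocks of size $w_j$.

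Let $\Sigma_j=\{0,1\}$ for $j\in J$ and $\Sigma_j=\{0\}$ otherwise. A \emph{seed} of length $d$ is an element of $\Sigma_1\times\dots\times\Sigma_d$. The public randomness is a table $G$ of independent uniform bits $G(u,\sigma)$, one for each leaf $u$ and each seed $\sigma$ of length $k-1$.

Given the input and the table, we define a bit $W(u,\sigma)$ for every node $u$ and every seed $\sigma$ whose length is the depth of $u$. It records whether the protocol wins when it continues from $u$ with seed $\sigma$.
\begin{itemize}
\item If $u$ is a leaf, then $W(u,\sigma)=1$ exactly when $G(u,\sigma)=X_k(u)$.
\item If $u$ has depth $j-1$ with $j\in J$, then for each block $B$ of children of $u$, let $\beta(u,\sigma,B)$ be the bit $\beta$ that maximizes $\sum_{y\in B}W(y,\sigma\beta)$, with ties resolved to $0$. Let $y^*$ be the child selected by $X_j(u)$, and let $B^*$ be its block. Set $W(u,\sigma)=W(y^*,\sigma\beta^*)$, where $\beta^*=\beta(u,\sigma,B^*)$.
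\item If $u$ has depth $j-1$ with $j\in[k-1]\setminus J$, set $W(u,\sigma)=W(y^*,\sigma0)$, where $y^*$ is again the selected child.
\end{itemize}

The players build a seed $\sigma_1\cdots\sigma_{k-1}$ as follows. Player $j\in J$ writes the bit $\beta(v_{j-1},\sigma_{<j},B)$ for every block $B$ of children of $v_{j-1}$, and $\sigma_j$ is the bit written for the block that contains $v_j$. For $j\notin J$, we set $\sigma_j=0$. Player $k$ outputs $G(v_{k-1},\sigma_1\cdots\sigma_{k-1})$.

This is a valid one-way protocol. Player $j$ recovers $v_{j-1}$ and $\sigma_{<j}$ from $X_{<j}$ and the blackboard. The values of $W$ at depth $j$ depend only on $G$ and $X_{>j}$, so player $j$ can compute the message. By the definition of $W$, the output is correct exactly when $W$ equals $1$ at the root.

To analyze the protocol, let
\[
\phi_w(x)=\frac{x}{\sqrt{1+6wx}},
\]
which is increasing for $x\geq0$. The following estimate is proved in Appendix~\ref{sec:binomial}.

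\begin{lemma}\label{lem:binomial}
Let $Z$ and $Z'$ be independent binomial variables with $w$ trials and success probability $p$. Then $\E[\max\{Z,Z'\}]/w\geq p+\phi_w(p(1-p))$.
\end{lemma}

\begin{lemma}\label{lem:wins}
There are numbers $p_0\geq p_1\geq\dots\geq p_{k-1}=1/2$ with the following properties. For every fixed input and every depth $d$, the bits $W(u,\sigma)$ at depth $d$ are independent, and each equals $1$ with probability $p_d$. Moreover,
\[
p_{j-1}\geq p_j+\phi_{w_j}(p_j(1-p_j))\qquad\text{for all }j\in J.
\]
\end{lemma}

\begin{proof}
The statement is clear at depth $k-1$. Suppose that it holds at depth $j$. For $u$ at depth $j-1$, the bit $W(u,\sigma)$ is a function of the bits $W(y,\sigma\beta)$, where $y$ is a child of $u$ and $\beta\in\Sigma_j$. These sets of bits are disjoint for different pairs $(u,\sigma)$, which gives independence. If $j\notin J$, then $p_{j-1}=p_j$.

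Suppose that $j\in J$. The pairs $(W(y,\sigma0),W(y,\sigma1))$ for $y\in B^*$ are independent and identically distributed, and $\beta^*$ is a symmetric function of these pairs. So $\Pr[W(y,\sigma\beta^*)=1]$ is the same for all $y\in B^*$. It therefore equals its average over $y\in B^*$, which is $\E[\max\{Z,Z'\}]/w_j$ for independent binomial variables $Z,Z'$ with parameters $w_j$ and $p_j$. This number does not depend on the input, $u$, or $\sigma$. We call it $p_{j-1}$ and apply Lemma~\ref{lem:binomial}.
\end{proof}

\begin{proof}[Proof of the first inequality of Theorem~\ref{thm:main}]
If some $c_j\geq b$, then player $j$ writes the answers below all children of $v_{j-1}$, and player $k$ is always correct. Otherwise, take $J=\{j:c_j\geq1\}$ and $w_j=\lceil b/c_j\rceil\leq2b/c_j$. Player $j$ then needs at most $c_j$ bits.

If $p_0\leq2/3$, then all $p_j$ lie in $[1/2,2/3]$, so $p_j(1-p_j)\geq2/9$. For $j\in J$, Lemma~\ref{lem:wins} gives
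\[
p_{j-1}-p_j\geq\frac{2/9}{\sqrt{1+4w_j/3}}\geq\frac29\sqrt{\frac{3}{7w_j}}\geq\frac29\sqrt{\frac{3c_j}{14b}}\geq\frac1{10}\sqrt{\frac{c_j}{b}}.
\]
Summing over $j$ shows $p_0\geq1/2+\Lambda/10$ in this case. Thus, in all cases,
\begin{equation}\label{eq:adv}
\adv_{b,k}(c_1,\dots,c_{k-1})\geq\min\{1/6,\Lambda/10\},
\end{equation}
which implies the stated inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rand}}\label{sec:proof-rand}

\begin{proof}
Success probability $2/3$ requires $\Lambda\geq1/120$ by Theorem~\ref{thm:main}. By Cauchy--Schwarz, $\sum_jc_j\geq b\Lambda^2/(k-1)=\Omega(b/k)$. Since the $c_j$ are integers, we also have $\sum_jc_j\geq\sum_j\sqrt{c_j}=\Omega(\sqrt b)$. Likewise, the longest message has at least one bit and at least $b\Lambda^2/(k-1)^2$ bits.

For the upper bounds, let $s\leq k-1$ players write $\lceil3b/s^2\rceil$ bits each. Then $\Lambda\geq\sqrt3>5/3$, so \eqref{eq:adv} gives success probability at least $2/3$. Taking $s=\min\{k-1,\lceil\sqrt b\rceil\}$ gives total cost at most $3b/s+s=O(b/k+\sqrt b)$. Taking $s=k-1$ gives messages of length $O(1+b/k^2)$.
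\end{proof}

The lower bound on the total cost does not rely on fixed message lengths. Suppose that messages are self-delimiting and that the transcript always has at most $c$ bits. After fixing the coins, we have $\sum_jh_j=\Ent(M_1,\dots,M_{k-1})\leq c$. Lemma~\ref{lem:uniform} and Cauchy--Schwarz then give $c\geq b/(300(k-1))$. If each of the first $k-1$ players writes at least one bit, then also $c\geq k-1$, and hence $c\geq\sqrt{b/300}$.

\subsection{Proofs of Theorems~\ref{thm:det} and~\ref{thm:mpj}}

Both upper bounds come from the next lemma. Its last step is a union bound in the style of Newman~\cite{New91}.

\begin{lemma}\label{lem:derand}
For every nonempty set $\mathcal D$ of inputs of $\TPJ_{b,k}$, there is a deterministic one-way protocol that is correct on $\mathcal D$ and has cost $O(b/k+k+\log(1+\ln|\mathcal D|))$.
\end{lemma}

\begin{proof}
For $k<10$, the trivial protocol suffices. Assume $k\geq10$, and let $w=\lfloor(k-2)/8\rfloor^2=\Theta(k^2)$. Use the protocol above with $J=\{2,\dots,k-1\}$ and all block sizes equal to $w$. It costs $(k-2)\lceil b/w\rceil=O(b/k+k)$ bits.

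Put $q_j=1-p_j\leq1/2$. We claim that $q_1<1/w$. Otherwise $q_j\geq1/w$ for all $j\geq1$. For $2\leq j\leq k-1$, we then have
\[
q_j-q_{j-1}\geq\phi_w(q_j/2)=\frac{q_j/2}{\sqrt{1+3wq_j}}\geq\frac14\sqrt{\frac{q_j}{w}}.
\]
Dividing by $\sqrt{q_j}+\sqrt{q_{j-1}}\leq2\sqrt{q_j}$ gives $\sqrt{q_j}-\sqrt{q_{j-1}}\geq1/(8\sqrt w)$. Summing over these $k-2$ values of $j$ gives $\sqrt{q_{k-1}}\geq1$, which contradicts $q_{k-1}=1/2$.

Call a table $G$ \emph{good} for an input if $W(y,0)=1$ for all $b$ children $y$ of the root. With a good table, the output is correct. Goodness does not depend on $X_1$, so player $1$ can test it. By Lemma~\ref{lem:wins} and the inequality $1-q\geq4^{-q}$ for $0\leq q\leq1/2$, a random table is good for a given input with probability
\[
(1-q_1)^b\geq4^{-bq_1}\geq4^{-b/w}.
\]
Sample $T=\lceil4^{b/w}(1+\ln|\mathcal D|)\rceil$ independent tables. A given input has no good table among them with probability at most $\exp(-T4^{-b/w})<1/|\mathcal D|$. So some fixed list of $T$ tables contains a good table for every input in $\mathcal D$. Player $1$ writes the index of a good table, and the other players use that table. This adds $2b/w+\log(1+\ln|\mathcal D|)+O(1)$ bits.
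\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
For any $2\leq s\leq k$, the last $s$ players all know the node $v_{k-s}$. The subtree below it is an instance of $\TPJ_{b,s}$, so they can solve the problem on their own. This smaller problem has at most $2^{b^{s-1}}\cdot b^{2b^{s-2}}=2^{O(b^{s-1})}$ inputs. Lemma~\ref{lem:derand} therefore gives cost $O(b/s+s\log b)$. Taking $s=\min\{k,\,1+\lceil\sqrt{b/\log b}\rceil\}$ proves the upper bound.

If $k\leq\sqrt{b/\log b}$, this bound is $O(b/k)$, and the matching lower bound follows from Theorem~\ref{thm:rand}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mpj}]
For the lower bound, let $b=\lfloor n^{1/(k-1)}\rfloor\geq2$. Each level of the $b$-ary tree of depth $k-1$ has at most $n$ nodes. Identify them with elements of $[n]$, and fix the unused entries of the input arbitrarily. This makes $\TPJ_{b,k}$ a special case of $\MPJ_{n,k}$, with each layer on the same forehead. Now apply Theorem~\ref{thm:rand}.

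For the upper bound, unfold the graph into an $n$-ary tree by setting
\[
X_1=i,\qquad X_j(a_1,\dots,a_{j-1})=f_j(a_{j-1})\quad(1<j<k),\qquad X_k(a_1,\dots,a_{k-1})=x(a_{k-1}).
\]
This preserves the answer, and player $j$ can compute every layer except $X_j$. At most $n^{kn}$ inputs of $\TPJ_{n,k}$ arise in this way. Lemma~\ref{lem:derand} gives cost $O(n/k+k+\log n)$, which is $O(n/k+\sqrt n)$ for $k\leq\lceil\sqrt n\rceil$.

For larger $k$, use only the last $s=\lceil\sqrt n\rceil$ players. The vertex reached after the first $k-s+1$ pointers is known to all of them except the first. It can therefore serve as the starting pointer of an instance of $\MPJ_{n,s}$, which costs $O(\sqrt n)$ bits.
\end{proof}

\section{Open problems}

Theorem~\ref{thm:det} leaves a gap of at most $\sqrt{\log b}$ when $k>\sqrt{b/\log b}$. It comes from the union bound in Lemma~\ref{lem:derand}, and we expect that it can be removed.

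\begin{conjecture}
For all $b,k\geq2$, we have $\DC(\TPJ_{b,k})=\Theta(b/k+\sqrt b)$.
\end{conjecture}

Our results do not determine the complexity of $\MPJ_{n,k}$, and they do not pass the barrier of $\log n$ players. Theorem~\ref{thm:rand} shows that the bound obtained from complete trees cannot be improved. It would be very interesting to run the copying process of Section~\ref{sec:lower} on graphs where paths merge.

Finally, that process copies classical histories. We do not know whether the lower bound of Theorem~\ref{thm:rand} holds for quantum messages.

\appendix
\section{Proof of Lemma~\ref{lem:binomial}}\label{sec:binomial}

We use the fourth moment method~\cite{Ber97}.

\begin{proof}
The cases $p=0$ and $p=1$ are immediate, so assume $0<p<1$. Let $\Delta=Z-Z'$. Then
\[
\E[\max\{Z,Z'\}]=wp+\tfrac12\E|\Delta|.
\]
The variable $\Delta$ is a sum of $w$ independent symmetric variables with values in $\{-1,0,1\}$. Each is nonzero with probability $\theta=2p(1-p)$. Writing $V=w\theta$, we have
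\[
\E[\Delta^2]=V,\qquad\E[\Delta^4]=w\theta+3w(w-1)\theta^2\leq V+3V^2.
\]
H\"older's inequality gives $\E[\Delta^2]\leq(\E|\Delta|)^{2/3}(\E[\Delta^4])^{1/3}$. Hence
\[
\E|\Delta|\geq\frac{V^{3/2}}{\sqrt{V+3V^2}}=\frac{V}{\sqrt{1+3V}}=2w\,\phi_w(p(1-p)).
\]
Substituting this in the first display and dividing by $w$ proves the lemma.
\end{proof}

\end{document}
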